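\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\IM}{\mathrm{Im}\,}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Resonance-free regions for non-smooth convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dirichlet resonances of convex obstacles are studied without smoothness of the boundary.
A logarithmic resonance-free region is obtained in every dimension for all $C^1$ convex obstacles,
and more generally for an open dense set of convex bodies which may have edges and vertices.
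Regions of power type are obtained under uniform convexity.
For $C^1$ obstacles with curvature bounded below, the cubic root region of
Harg\'e--Lebeau and Sj\"ostrand--Zworski is established with the optimal constant.
The proofs are based on the complex distortion along the gradient of a convex function
and on estimates of quadratic forms.
\end{abstract}

\section{Introduction}
We consider the Dirichlet Laplacian
\[ P=-\Delta \quad\text{on}\quad \Omega=\R^n\setminus K,\qquad n\ge 2, \]
with the form domain $H^1_0(\Omega)$, where $K$ is a compact convex set with non-empty interior.
The resolvent $R(\lambda)=(P-\lambda^2)^{-1}$, $\IM\lambda>0$, continues meromorphically to $\RE\lambda>0$
as a map from $L^2_{\mathrm{comp}}$ to the functions which are locally in the domain of $P$.
This needs no regularity of $\partial K$ (see \cite{SZ91}, \cite[Chapter 4]{DZ}).
Its poles are the resonances. We ask how far from the real axis they must lie when $\partial K$ is not smooth.

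For $p\in\partial K$, let $N(p)$ be the set of outer unit normals of the supporting hyperplanes at $p$.
We measure the size of the corners by
\[ \alpha(K)=\sup_{p\in\partial K}\mathrm{diam}\,N(p). \]

\begin{assumption}
We have $\alpha(K)<\alpha_n$. Here $\alpha_n>0$ is a constant depending only on $n$, which is fixed in section 2.
\end{assumption}

The boundary is $C^1$ if and only if $\alpha(K)=0$.
Since limits of supporting hyperplanes are supporting hyperplanes, $\alpha$ is upper semicontinuous in the Hausdorff metric.
Thus Assumption 1 defines an open dense set of convex bodies.
It contains every $C^1$ body and every polytope sufficiently close to a given $C^1$ body.

Our first main theorem is the logarithmic region.

\begin{thm}
There exists $c_n>0$, depending only on $n$, with the following property.
If Assumption 1 holds, then for some $k_0$ there is no resonance in
\[ \RE\lambda\ge k_0,\qquad \IM\lambda\ge-\frac{c_n}{\mathrm{diam}\,K}\log\RE\lambda . \]
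\end{thm}

For $C^\infty$ non-trapping obstacles, logarithmic regions with arbitrarily large constants follow from
the work of Lax--Phillips \cite{LP} and Vainberg \cite{V} and the propagation of singularities of Melrose--Sj\"ostrand \cite{MS}.
For star-shaped obstacles, the multiplier method gives a resonance-free strip
(Lax--Morawetz--Phillips \cite{LMP}; see also Hintz--Zworski \cite{HZ}),
and the corresponding estimate on the real axis holds without smoothness (Chandler-Wilde--Monk \cite{CM}).
Propagation of defect measures is available for $C^3$ and $C^2$ boundaries (Burq \cite{B}, Burq--Dehman--Le Rousseau \cite{BDL}),
but it does not give a rate.
Baskin--Wunsch \cite{BW} obtained a logarithmic region for non-trapping polygons in the plane, with arbitrary angles.
See Galkowski \cite{G} and Hillairet--Wunsch \cite{HW} for the optimal regions in the presence of cone points.
To our knowledge, nothing beyond a fixed strip was known for general $C^1$ convex obstacles
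or for polytopes in dimension $n\ge3$.

We next consider obstacles without flat pieces.

\begin{assumption}[uniform convexity]
There exist $m\ge2$ and $b>0$ such that
\[ (y-p)\cdot\nu\le-b|y-p|^m\qquad\text{for all } p\in\partial K,\ \nu\in N(p),\ y\in K. \]
\end{assumption}

\begin{thm}
Under Assumptions 1 and 2, there exist $c>0$ and $k_0$ such that there is no resonance in
\[ \RE\lambda\ge k_0,\qquad \IM\lambda\ge-c(\RE\lambda)^{\frac1{2m-1}} . \]
\end{thm}

For $m>2$ the curvature may vanish, and Theorem 2 appears to be new even for $C^\infty$ boundaries.

For $m=2$ and $b=1/(2R)$, Assumption 2 says that $K$ lies in the ball of radius $R$ centered at $p-R\nu$.
This is the weak form of the condition that all principal curvatures are at least $1/R$.
In this case we determine the constant. Let $-\zeta_1=-2.338\dots$ be the largest zero of the Airy function.

\begin{thm}
Suppose that $\partial K$ is $C^1$ and that Assumption 2 holds with $m=2$ and $b=1/(2R)$.
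Then for every $\varepsilon>0$ there exists $k_0$ such that there is no resonance in
\[ \RE\lambda\ge k_0,\qquad
\IM\lambda\ge-\Bigl(2^{-1/3}\cos\frac\pi6\,\zeta_1-\varepsilon\Bigr)R^{-2/3}(\RE\lambda)^{1/3}. \]
\end{thm}

The constant is attained by the ball of radius $R$, by the asymptotics of the zeros of Hankel functions \cite{O}.
Cubic root regions were proved by Bardos--Lebeau--Rauch \cite{BLR} for analytic non-trapping obstacles.
For $C^\infty$ obstacles with positive curvature, they are due to Harg\'e--Lebeau \cite{HL} and Sj\"ostrand--Zworski \cite{SZ95},
with the above constant and a more precise remainder.
See also \cite{SZ99} for the band structure and Jin \cite{J} for other boundary conditions.
These works rely on microlocal analysis on a smooth boundary.
Theorem 3 requires no derivative of the normal vector.
It applies, for instance, to the unit ball of the $\ell^p$ norm for $1<p<2$, whose curvature is unbounded.

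Our starting point is the construction of Kameoka \cite{K} for Stark Hamiltonians.
There the distorting vector field is the gradient of a mollified distance to a convex set.
Convexity then gives a sign to the imaginary part of the distorted Laplacian in the form sense \cite[Lemma 2.1]{K},
so that a quadratic form estimate can replace ellipticity.
We take the obstacle itself as the convex set and let the scale of the mollification shrink to zero at $\partial K$.
The regularized distance $\rho$ of Lieberman \cite{L} does this and preserves convexity.
We distort along
\[ x\mapsto x+i\nabla F_*(x),\qquad F_*=\tfrac{\sqrt3}{2}\rho^2 . \]
Scaling up to the boundary with the angle $\pi/3$ is the idea of \cite{HL},
and the comparison with the Airy operator comes from \cite{HL} and \cite{SZ95}.
Convex functions of the distance are also used for complex scaling in \cite{SZ93}.

The roughness of $\partial K$ enters the distorted operator only through a potential of size $\alpha_n\rho^{-2}$ near $K$.
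The dissipation controls this potential by Hardy's inequality.
For Theorem 1 we compare two contours. On the first, the Dirichlet condition forces a resonant state to decay
like a power towards the boundary; here we use the hole-filling argument of Widman \cite{W}.
On the second, the outgoing condition forbids such decay.
Passing from one contour to the other costs only a small power of $\RE\lambda$ in the logarithmic region.

\begin{remark}
The smallness of the corners is used to absorb the above potential, and we have not been able to remove it.
In particular, the cube is not covered.
We do not prove that the regions in Theorem 1, or in Theorem 2 for $m>2$, are optimal.
\end{remark}

The plan of the paper is the following.
Section 2 introduces the distortion and proves the basic energy estimate.
Theorem 1 is proved in section 3, and Theorems 2 and 3 are proved in section 4.

\section{Complex distortion}
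After a translation and a dilation, we may assume that $0\in K$ and $\mathrm{diam}\,K=1$.
The constants $c,C>0$ depend only on $n$, while $c_K,C_K$ may also depend on $K$.
The dot product on $\mathbb{C}^n$ is bilinear, $f''$ is the Hessian of $f$, and $\partial^j$ is any derivative of order $j$.
Norms are those of $L^2(\Omega)$. Assumption 1 is in force throughout.

\subsection{Regularized distance}
Let $d=\mathrm{dist}(\cdot,K)$ and let $\pi(x)$ be the point of $K$ nearest to $x$.
The function $d$ is convex, and $\nabla(d^2/2)=x-\pi(x)$ is $1$-Lipschitz.
Hence $d\in C^{1,1}_{\mathrm{loc}}(\Omega)$, $0\le d''\le1/d$ and $\nabla d(x)\in N(\pi(x))$ on $\Omega$.

Fix an even $\phi\in C_c^\infty(\{|y|<1\})$ with $\phi\ge0$ and $\int\phi=1$, and set
\[ \tilde d(x,t)=\int d(x-ty/8)\phi(y)\,dy . \]
This function is convex in $(x,t)$, $1$-Lipschitz in $x$ and $\frac18$-Lipschitz in $t$.
We define $\rho(x)$ as the unique solution of $\rho=\tilde d(x,\rho)$.
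For $x\in\Omega$, let $\omega(x)$ be the diameter of the set $\{\nabla d(y)\mid |y-x|\le\rho(x)/8\}$.

\begin{lemma}\label{l:rho}
The function $\rho$ is convex on $\R^n$ and smooth on $\Omega$, and $\frac89d\le\rho\le\frac87d$.
On $\Omega$ we have $\frac89\le|\nabla\rho|\le\frac87$, $\omega\le\frac13$ and
\[ |\nabla\rho-\nabla d|\le C\omega,\qquad |\partial^j\rho|\le C\omega\rho^{1-j}\quad(j=2,3,4). \]
Moreover $\limsup_{\rho(x)\to0}\omega(x)\le\alpha(K)$.
\end{lemma}
\begin{proof}
Since $t-\tilde d(x,t)$ is strictly increasing in $t$, the epigraph of $\rho$ is the convex set $\{\tilde d(x,t)\le t\}$.
We have $\rho\ge0$ and $|\rho-d|\le\rho/8$, which gives the comparison with $d$.
The ball in the definition of $\omega(x)$ has radius at most $d(x)/7$, and $d''\le7/(6d(x))$ on it. Hence $\omega\le1/3$.

The function $\tilde d$ is smooth for $t>0$. By the implicit function theorem $\rho$ is smooth on $\Omega$, and
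\[ \nabla\rho=(1-\partial_t\tilde d)^{-1}\nabla_x\tilde d . \]
This gives $|\nabla\rho|\le8/7$. The lower bound follows from $\rho(x)\le\nabla\rho(x)\cdot(x-\pi(x))$.

Fix $x\in\Omega$ and write $d=L+e$, where $L$ is the affine function tangent to $d$ at $x$.
On the above ball, $|\nabla e|\le\omega$ and $|e|\le\omega\rho/8$.
Since $\phi$ is even, $\tilde d-L$ is the mollification of $e$ at the scale $t/8$.
Thus at the point $(x,\rho(x))$ we have
\begin{equation}\label{e:dt}
|\nabla_x\tilde d-\nabla d|\le\omega,\qquad|\partial_t\tilde d|\le\omega/8,\qquad
|\partial_{x,t}^j\tilde d|\le C\omega\rho^{1-j}\quad(j=2,3,4).
\end{equation}
The estimates of the derivatives of $\rho$ follow by differentiating $\rho=\tilde d(x,\rho)$.
The last statement holds since $\pi$ is $1$-Lipschitz and $\{(p,\nu)\mid p\in\partial K,\ \nu\in N(p)\}$ is compact.
\end{proof}

In particular, $\omega\le\alpha_n$ near $\partial K$. We write $\partial_\rho=\nabla\rho\cdot\nabla$.
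For a real smooth function $h=h(\rho)$ and $v\in C_c^\infty(\Omega)$, the expansion of $\|\partial_\rho v-hv\|^2\ge0$ gives
\begin{equation}\label{e:ric}
\|\partial_\rho v\|^2\ge-\int\bigl(h'|\nabla\rho|^2+h^2+h\Delta\rho\bigr)|v|^2 .
\end{equation}

\begin{lemma}\label{l:hardy}
If $\alpha_n$ is small, then $\|v/\rho\|^2\le5\|\partial_\rho v\|^2+C_K\|v\|^2$ for $v\in H^1_0(\Omega)$.
\end{lemma}
\begin{proof}
For $h=1/(2\rho)$, the right hand side of \eqref{e:ric} is at least $\int(\frac14-C\omega)\rho^{-2}|v|^2$.
We have $\frac14-C\omega\ge\frac15$ near $\partial K$, and $\rho^{-2}$ is bounded elsewhere.
The lemma follows by density.
\end{proof}

\subsection{Distorted resonant states}
From now on, $\lambda=k-i\tau$ is a resonance with $k$ large and $0\le\tau\le k^{1/2}$.
It suffices to consider these, since $R(\lambda)$ is holomorphic for $\IM\lambda>0$
and the regions in our theorems lie in $\tau\le k^{1/2}$ for large $k$.

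The free resolvent $R_0(\lambda)$ has the kernel $E_\lambda(|x-y|)$, where
\[ E_\lambda(\ell)=\frac i4\Bigl(\frac{\lambda}{2\pi\ell}\Bigr)^{\frac n2-1}H^{(1)}_{\frac n2-1}(\lambda\ell) \]
is holomorphic in $\RE\ell>0$.
If $\chi_0\in C_c^\infty(\R^n)$ equals $1$ near $K$, then
$(1-\chi_0)R(\lambda)=R_0(\lambda)(1-\chi_0+[\Delta,\chi_0]R(\lambda))$ by analytic continuation.
Taking the leading Laurent coefficient at the resonance, we obtain $u\ne0$ with $(\Delta+\lambda^2)u=0$ in $\Omega$ and
\begin{equation}\label{e:out}
\chi_0u\in H^1_0(\Omega),\qquad(1-\chi_0)u=R_0(\lambda)[\Delta,\chi_0]u
\end{equation}
for every such $\chi_0$. We set
\[ \U=\{x+iy\in\mathbb{C}^n\mid (x-p)\cdot y>0\ \text{ for all } p\in K \text{ with } |x-p|\le|y|\}. \]
This set is open and $\U\cap\R^n=\Omega$.
It is stable under $x+iy\mapsto x+isy$ for $0\le s\le1$, and is therefore connected.

\begin{lemma}
The function $u$ extends holomorphically to $\U$, and $(\sum_j\partial_{z_j}^2+\lambda^2)u=0$ there.
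\end{lemma}
\begin{proof}
Define $\U_\delta$ in the same way with $K$ replaced by $\{d\le\delta\}$, and take $\chi_0$ supported in $\{d<\delta\}$.
For $z=x+iy\in\U_\delta$ and $d(p)\le\delta$, the number
\[ (z-p)\cdot(z-p)=|x-p|^2-|y|^2+2i(x-p)\cdot y \]
does not lie in $(-\infty,0]$. Let $\ell(z,p)$ be its square root with positive real part. Then
\begin{equation}\label{e:rep}
u(z)=\int E_\lambda(\ell(z,p))\,([\Delta,\chi_0]u)(p)\,dp
\end{equation}
is a holomorphic extension to $\U_\delta$ by \eqref{e:out}.
The connected sets $\U_\delta$ increase to $\U$ as $\delta\to0$, and the equation persists by analyticity.
\end{proof}

We use the contours $\Phi(x)=x+i\nabla F(x)$, where $F=F_*+G$ and one of the following holds.
\begin{itemize}
\item[(a)] $G$ is smooth and convex, vanishes near $K$, satisfies $G''\le I$, and has bounded third and fourth derivatives.
\item[(b)] $G=\theta|x|^2/2$ with small $\theta>0$.
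\end{itemize}
In both cases $F$ is convex, and Lemma \ref{l:rho} shows that on $\Omega$
\begin{equation}\label{e:F}
\nabla\rho\otimes\nabla\rho\le F_*''=\sqrt3(\nabla\rho\otimes\nabla\rho+\rho\rho'')\le CI,\qquad
|\partial^jF_*|\le C\omega\rho^{2-j}\quad(j=3,4).
\end{equation}

In case (a), $(x-p)\cdot\nabla F(x)\ge F(x)>0$ for $x\in\Omega$ and $p\in K$. Hence $\Phi(\Omega)\subset\U$.

In case (b), there is $B=B(n)$ such that $\Phi(x)\in\U$ if $\rho(x)\ge B\theta$ and $\theta\le1/B$.
Indeed, $|x|\le1+2\rho$ gives $\theta|x|\le3\rho/B$, and so $y=\nabla F(x)$ satisfies $|y|\le C\rho$.
If $p\in K$ and $|x-p|\le|y|$, then $(x-p)\cdot y\ge\sqrt3\rho^2-3C\rho^2/B>0$ for large $B$.

On these sets we define
\[ w=J^{1/2}\,u\circ\Phi,\qquad J=\det(I+iF''),\qquad A=(I+iF'')^{-2}, \]
where $J^{1/2}$ is the product of the principal square roots of the eigenvalues of $I+iF''$. Note that $1\le|J|\le C$.
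The chain rule gives $-J^{-1}\mathrm{div}(JA\nabla(u\circ\Phi))=\lambda^2u\circ\Phi$. Thus
\begin{equation}\label{e:w}
-\mathrm{div}(A\nabla w)+qw=\lambda^2w,\qquad q=-J^{-1/2}\mathrm{div}(JA\nabla J^{-1/2}).
\end{equation}
By \eqref{e:F}, the potential satisfies
\begin{equation}\label{e:q}
|q|\le C(\omega\rho^{-2}+q_G),\qquad q_G=|\partial^3G|^2+|\partial^4G|.
\end{equation}

The functions $w$ and $\nabla w$ decay exponentially at infinity.
To see this, let $p$ be in a bounded set and let $|x|$ be large. Then $\ell=\ell(\Phi(x),p)$ satisfies
\[ \IM\ell^2\ge2(F(x)-F(p))\ge c|x|^2,\qquad|\ell|^2\le C|x|^2. \]
Hence $\IM\ell\ge c|x|$, and $\IM(\lambda\ell)\ge|x|$ since $k$ is large and $\tau\le k^{1/2}$.
The decay follows from \eqref{e:rep} and the asymptotics of the Hankel functions.

The next lemma is where convexity gives the sign. We set $f(\mu)=2\mu(1+\mu^2)^{-2}$.

\begin{lemma}\label{l:sign}
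There exists $\gamma\in(0,\pi/2)$, depending only on $n$, such that for $\xi\in\mathbb{C}^n$,
\begin{gather}
|A\xi|\le|\xi|,\qquad \RE(e^{i\gamma}A\xi\cdot\bar\xi)\ge c|\xi|^2,\label{e:sect}\\
-\IM(A\xi\cdot\bar\xi)=f(F'')\xi\cdot\bar\xi\ge cF''\xi\cdot\bar\xi,\qquad
|A\nabla\rho\cdot\xi|^2\le CF''\xi\cdot\bar\xi .\label{e:sign}
\end{gather}
The estimates \eqref{e:sect} also hold for $F=\beta F_*+\theta|x|^2/2$ with $\beta,\theta\in[0,1]$.
\end{lemma}
\begin{proof}
Diagonalize $F''$. Its eigenvalues $\mu$ lie in $[0,C]$, and
\[ (1+i\mu)^{-2}=(1-\mu^2-2i\mu)(1+\mu^2)^{-2} \]
has its argument in $[-2\arctan C,0]$. This proves all but the last inequality, with $\gamma=\arctan C$.
The last one follows from $|(A-I)\xi|^2\le CF''\xi\cdot\bar\xi$ and $|\nabla\rho\cdot\xi|^2\le F''\xi\cdot\bar\xi$.
\end{proof}

We next compare the values of $u$ on nearby contours.

\begin{prop}\label{p:comp}
There exists $c_0=c_0(n)>0$ with the following property.
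Let $F_0,F_1$ be of the form $\beta F_*+\theta|x|^2/2$ with $\beta,\theta\in[0,1]$, and set $F_s=(1-s)F_0+sF_1$.
Suppose that on the layer $\{r/2\le\rho\le3r\}$ we have
\[ x+i\nabla F_s(x)\in\U\quad(0\le s\le1),\qquad|\nabla F_1-\nabla F_0|\le V\le c_0r . \]
Then $u_s(x)=u(x+i\nabla F_s(x))$ satisfies
\[ \int_{r<\rho<2r}|u_1|^2\le Ce^{CkV}\int_{r/2<\rho<3r}|u_0|^2 . \]
\end{prop}
\begin{proof}
With a constant $C_0$ to be chosen, we set
\[ t=\bigl(\min\{\rho-r/2,\,3r-\rho\}-C_0Vs\bigr)_+,\qquad M=\frac{t^3}{1+kt}. \]
Then $t\le\rho$ and $|\nabla M|\le CM/t$.
The function $u_s$ satisfies $|\mathrm{div}(A\nabla u_s)+\lambda^2u_s|\le C\rho^{-1}|\nabla u_s|$, where $A$ is associated with $F_s$.
We multiply by $e^{i\gamma}M\bar u_s$, integrate by parts and use \eqref{e:sect}. This gives
\begin{equation}\label{e:cacc}
\int M|\nabla u_s|^2\le C\int M(k+t^{-1})^2|u_s|^2=C\int t(1+kt)|u_s|^2 .
\end{equation}
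Since $t^4=M\cdot t(1+kt)$, the Cauchy--Schwarz inequality implies
\[ \int t^2|u_s||\nabla u_s|\le C\int t(1+kt)|u_s|^2. \]
We also have $\partial_su_s=i(\nabla F_1-\nabla F_0)\cdot(I+iF_s'')^{-1}\nabla u_s$, and so $|\partial_su_s|\le V|\nabla u_s|$.
Therefore
\[ \frac{d}{ds}\int t^2|u_s|^2\le-2C_0V\int t|u_s|^2+CV\int t(1+kt)|u_s|^2\le CkV\int t^2|u_s|^2 \]
if $C_0$ is large. Take $c_0=1/(4C_0)$. Then $t\ge r/4$ on $\{r<\rho<2r\}$ at $s=1$, while $t\le2r$ everywhere.
Gronwall's inequality completes the proof.
\end{proof}

\begin{prop}\label{p:H1}
In case \textup{(a)}, $w\in H^1_0(\Omega)$, and $w$ does not vanish on any non-empty open set.
\end{prop}
\begin{proof}
For the first claim it remains to consider a neighborhood of $\partial K$, where $G=0$. Here $\lambda$ is fixed.
Take an integer $j_0$ such that $|\nabla F_*|\le j_0c_0\rho/3$, and set
\[ u^{(j)}(x)=u\bigl(x+i(j/j_0)\nabla F_*(x)\bigr),\qquad 0\le j\le j_0 . \]
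By \eqref{e:out} and Lemma \ref{l:hardy}, $u^{(0)}/\rho$ is square integrable near $\partial K$.
We apply Proposition \ref{p:comp} to $u^{(j)}$ and $u^{(j+1)}$, multiply by $r^{-2}$ and sum over dyadic $r\le1$.
By induction on $j$, the function $u^{(j_0)}/\rho$ is square integrable near $\partial K$.
So is $\nabla u^{(j_0)}$, by \eqref{e:cacc} with $V=0$ on each dyadic layer.
Since $|\nabla J|\le C/\rho$ near $\partial K$, we obtain $w\in H^1(\Omega)$ and $w/\rho\in L^2(\Omega)$.
Cutting off the layer $\{\rho<\delta\}$ and letting $\delta\to0$ shows that $w\in H^1_0(\Omega)$.

The matrix $\Phi'$ is invertible. Hence, if $w$ vanishes near $x$, then all complex derivatives of $u$ vanish at $\Phi(x)$.
This contradicts $u\ne0$, since $\U$ is connected.
\end{proof}

\subsection{Energy estimate}
We denote the dissipation by
\[ D[v]=\int F''\nabla v\cdot\nabla\bar v . \]
By \eqref{e:F}, we have $\|\partial_\rho v\|^2\le D[v]\le C\|\nabla v\|^2$.

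\begin{prop}\label{p:energy}
Suppose that $\alpha_n$ is small.
Let $\chi=\chi(\rho)$ be a real Lipschitz function such that $\chi'$ is compactly supported in $(0,\infty)$.
In case \textup{(b)}, suppose that $\chi=0$ for $\rho\le2B\theta$. Then $v=\chi w$ satisfies
\begin{align}
D[v]+\|v/\rho\|^2&\le C(k\tau+C_K)\|v\|^2+C\int q_G|v|^2+C\|\chi'w\|^2,\label{e:im}\\
k^2\|v\|^2&\le C\Bigl(\|\nabla v\|^2+\|v/\rho\|^2+\int q_G|v|^2+\|\chi'w\|^2\Bigr).\label{e:re}
\end{align}
\end{prop}
\begin{proof}
In both cases $\chi w$ and $\chi^2w$ belong to $H^1_0(\Omega)$.
By \eqref{e:q} and Lemma \ref{l:hardy}, we may test \eqref{e:w} with $\chi^2\bar w$. Since $A$ is symmetric, this gives
\begin{equation}\label{e:id}
\int A\nabla v\cdot\nabla\bar v+\int q|v|^2-\lambda^2\|v\|^2
=\int A\nabla\chi\cdot(w\nabla\bar v-\bar w\nabla v)+\int A\nabla\chi\cdot\nabla\chi\,|w|^2 .
\end{equation}
As $\nabla\chi=\chi'\nabla\rho$, Lemma \ref{l:sign} bounds the right hand side by $C\|\chi'w\|(D[v]^{1/2}+\|\chi'w\|)$.
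Taking absolute values, we obtain \eqref{e:re}.

Next we take imaginary parts. By $\IM\lambda^2=-2k\tau$, \eqref{e:sign} and \eqref{e:q},
\[ cD[v]\le(2k\tau+C_K)\|v\|^2+C\alpha_n\|v/\rho\|^2+C\int q_G|v|^2+C\|\chi'w\|^2 . \]
Lemma \ref{l:hardy} gives $\|v/\rho\|^2\le5D[v]+C_K\|v\|^2$.
Since $c$ and $C$ depend only on $n$, we can now fix $\alpha_n$ so that Lemma \ref{l:hardy} holds and $5C\alpha_n\le c/2$.
This proves \eqref{e:im}.
\end{proof}

\section{Logarithmic region}
In this section we assume that
\[ 0\le\tau\le\varepsilon\log k, \]
where $\varepsilon>0$ will be chosen depending only on $n$.
We write $w$ for the distorted state with $G=0$, and $w_\theta$ for the one with $G=\theta|x|^2/2$.
In both cases $q_G=0$. We set
\[ H(r)=\int_{\rho<r}\frac{|w|^2}{\rho^2},\qquad r_2=k^{-2/3}. \]
By Proposition \ref{p:H1}, we have $0<H(r)<\infty$ for all $r>0$.

We first use the Dirichlet condition.

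\begin{lemma}\label{l:in}
There exists $a=a(n)>0$ such that, for large $k$,
\[ H(r)\le C(r/r_2)^aH(r_2)\quad(0<r\le r_2),\qquad H(r_2)\le Cr_2^{-2}\int_{r_2<\rho<2r_2}|w|^2 . \]
\end{lemma}
\begin{proof}
Let $r\le r_2$. Take $\chi=1$ for $\rho\le r$ and $\chi=0$ for $\rho\ge2r$, linear in between.
Then $\|\chi w\|^2\le4r_2^2\|\chi w/\rho\|^2$, and $(k\tau+C_K)r_2^2\to0$ as $k\to\infty$.
Hence the first term on the right hand side of \eqref{e:im} is absorbed, and
\[ H(r)\le Cr^{-2}\int_{r<\rho<2r}|w|^2\le4C\,(H(2r)-H(r)). \]
This contains the second claim. It also gives $H(r)\le\frac{4C}{1+4C}H(2r)$, and the first claim follows by iteration.
\end{proof}

We next use the outgoing condition.

\begin{lemma}\label{l:out}
There exists $C_1=C_1(n)$ such that, for $\theta=2C_1\varepsilon k^{-1}\log k$, large $k$ and $r\ge2B\theta$,
\[ \int_{\rho>2r}\frac{|w_\theta|^2}{\rho^2}\le Cr^{-2}\int_{r<\rho<2r}|w_\theta|^2 . \]
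\end{lemma}
\begin{proof}
Take $\chi=0$ for $\rho\le r$ and $\chi=1$ for $\rho\ge2r$, linear in between, and set $v=\chi w_\theta$.
Now $F''\ge\theta I$, so that $\theta\|\nabla v\|^2\le D[v]$.
We multiply \eqref{e:re} by $\theta\le1$ and combine it with \eqref{e:im}. This gives
\[ \theta k^2\|v\|^2+\|v/\rho\|^2\le C_1(k\tau+C_K)\|v\|^2+C_1\|\chi'w_\theta\|^2 \]
with $C_1$ independent of $\theta$. Our choice of $\theta$ ensures $C_1(k\tau+C_K)\le\theta k^2$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Take $\theta$ as in Lemma \ref{l:out} and set $r_1=\max\{2B,2/c_0\}\,\theta$.
For large $k$ we have $4r_1\le r_2$, and $|x|\le2$ on $\{\rho\le3r_2\}$.
Thus Proposition \ref{p:comp} applies to the pair $F_*$, $F_*+\theta|x|^2/2$, in either order,
with $V=2\theta$ and $r=r_1$ or $r=r_2$. The factor $e^{CkV}$ is at most $k^{C\varepsilon}$.

We apply in turn Lemma \ref{l:in}, Proposition \ref{p:comp} with $r=r_2$, Lemma \ref{l:out} with $r=r_1$,
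Proposition \ref{p:comp} with $r=r_1$, and Lemma \ref{l:in} again:
\begin{align*}
H(r_2)&\le Cr_2^{-2}\int_{r_2<\rho<2r_2}|w|^2
\le Ck^{C\varepsilon}\int_{\rho>2r_1}\frac{|w_\theta|^2}{\rho^2}\\
&\le Ck^{C\varepsilon}r_1^{-2}\int_{r_1<\rho<2r_1}|w_\theta|^2
\le Ck^{C\varepsilon}H(3r_1)
\le Ck^{C\varepsilon}\Bigl(\frac{r_1}{r_2}\Bigr)^aH(r_2).
\end{align*}
Here $r_1/r_2\le Ck^{-1/3}\log k$, and $C$ and $a$ depend only on $n$.
Choose $\varepsilon\le1$ with $C\varepsilon<a/4$. Then $H(r_2)=0$ for large $k$, which is a contradiction.
Undoing the dilation, we obtain the theorem with $c_n=\varepsilon/2$.
\end{proof}

\section{Uniformly convex obstacles}
Assumption 2 holds throughout this section.

\subsection{Regions of power type}
We add to $F_*$ a convex function which is strictly convex outside a thin layer.
In this subsection we may assume that $b\le1$.

\begin{lemma}\label{l:G}
For small $r,\varepsilon>0$ and $\kappa=br^{1-2/m}$, there exists $G$ as in case \textup{(a)} such that
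\[ q_G\le C\varepsilon r^{-2}\quad\text{on }\R^n,\qquad G''\ge2\varepsilon\kappa rI\quad\text{on }\{d\ge16r\}. \]
\end{lemma}
\begin{proof}
We set
\[ \psi(x)=\max\bigl\{(x-p)\cdot\nu+\kappa|x-p|^2\bigm| p\in\partial K,\ \nu\in N(p)\bigr\}. \]
The choice $p=\pi(x)$, $\nu=\nabla d(x)$ shows that $\psi\ge d$ on $\Omega$.
For $s\ge0$ we have $\kappa s^2-bs^m\le r$, as is seen by treating $s\le r^{1/m}$ and $s\ge r^{1/m}$ separately.
Hence $\psi\le r$ on $K$ by Assumption 2.
The function $\psi-\kappa|x|^2$ is a maximum of affine functions with slopes at most $3$.
Thus it is convex and $3$-Lipschitz, and $|\nabla\psi|\le7$ for $|x|\le2$.

Let $\psi_r$ be the convolution of $\psi$ with $r^{-n}\phi(\cdot/r)$. Then $\psi_r\ge\psi$ by convexity, and
\[ \psi_r''\ge2\kappa I,\qquad|\partial^j\psi_r|\le Cr^{1-j}\quad(j=2,3,4),\qquad\psi_r\le15r\quad\text{on }\{d\le r\}. \]
Fix a smooth convex function $g$ with $g=0$ on $(-\infty,15]$ and $g'=1$ on $[16,\infty)$.
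We set $G=\varepsilon r^2g(\psi_r/r)$. This vanishes on $\{d\le r\}$, and
\[ G''=\varepsilon g''(\psi_r/r)\,\nabla\psi_r\otimes\nabla\psi_r+\varepsilon r\,g'(\psi_r/r)\,\psi_r'' . \]
The first term is supported in $\{d\le16r\}$, where $|\nabla\psi_r|\le7$.
Hence $|\partial^jG|\le C\varepsilon r^{2-j}$ for $j=2,3,4$. Finally, $g'(\psi_r/r)=1$ on $\{d\ge16r\}$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\varepsilon>0$ be a small constant. We define $r$ by $\varepsilon\kappa r^3k^2=1$, that is,
\[ r=(\varepsilon bk^2)^{-\frac{m}{4m-2}} . \]
Then $r\to0$ and $kr\to\infty$ as $k\to\infty$. Let $w$ be the distorted state for the function $G$ of Lemma \ref{l:G}.

Take $\chi=0$ for $\rho\le20r$ and $\chi=1$ for $\rho\ge21r$, linear in between.
Its support lies in $\{d\ge16r\}$. Thus \eqref{e:re} implies
\[ k^2\|\chi w\|^2\le C\int_{d\ge16r}|\nabla w|^2+Cr^{-2}\|w\|^2
\le\frac{C}{\varepsilon\kappa r}D[w]+Cr^{-2}\|w\|^2 . \]
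We also have $\|(1-\chi)w\|\le21r\|w/\rho\|$. Since $kr\to\infty$, we obtain for large $k$
\[ \|w\|^2\le Cr^2\bigl(D[w]+\|w/\rho\|^2\bigr), \]
where $C$ is independent of $\varepsilon$. We insert \eqref{e:im} with $\chi=1$ and use $w\ne0$. This gives
\[ 1\le C\,(r^2k\tau+C_Kr^2+\varepsilon). \]
Fix $\varepsilon$ with $C\varepsilon\le1/2$. Then $\tau\ge c\,k^{-1}r^{-2}=c_Kk^{1/(2m-1)}$ for large $k$.
\end{proof}

\subsection{The optimal constant}
We now assume the hypotheses of Theorem 3 and take $G=0$.
By Lemma \ref{l:rho}, $\omega(x)\to0$ as $\rho(x)\to0$. We first transfer the curvature bound to $F_*$.

\begin{lemma}\label{l:curv}
We have $F_*''\ge c_K\min\{\rho,1\}I$ on $\Omega$.
Moreover, for every $\eta>0$ there exists $\rho_\eta>0$ such that on $\{\rho\le\rho_\eta\}$ we have $\omega\le\eta$ and
\[ f(F_*'')\ge(1-\eta)\frac{\sqrt3}{8}\Bigl(\nabla\rho\otimes\nabla\rho+\frac{16\rho}{R}I\Bigr). \]
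\end{lemma}
\begin{proof}
Let $x\in\Omega$ and $x_0=\pi(x)-R\nabla d(x)$.
Since $K$ lies in the ball of radius $R$ centered at $x_0$, we have $d(y)\ge|y-x_0|-R$ for all $y$, with equality at $y=x$.
Hence $d''\ge(I-\nabla d\otimes\nabla d)/(R+d)$ almost everywhere in $\Omega$.

We differentiate $\rho=\tilde d(x,\rho)$ twice in the direction of a unit vector $e$:
\[ (1-\partial_t\tilde d)\,\rho''e\cdot e=\int d''(x-\rho y/8)\,e_y\cdot e_y\ \phi(y)\,dy,\qquad
e_y=e-\frac{\nabla\rho\cdot e}{8}\,y . \]
Set $\nu_y=\nabla d(x-\rho y/8)$. The mean of $\nu_y$ with respect to $\phi$ is $(1-\partial_t\tilde d)\nabla\rho$.
Thus $|\nu_y\cdot e|\le\omega+\frac98|\nabla\rho\cdot e|$,
and the component of $e_y$ orthogonal to $\nu_y$ has length at least $1-\omega-\frac54|\nabla\rho\cdot e|$.
Using \eqref{e:dt} and $d(x-\rho y/8)\le2\rho$, we obtain
\begin{equation}\label{e:hess}
\rho''e\cdot e\ge\frac{\bigl(1-\omega-\frac54|\nabla\rho\cdot e|\bigr)_+^2}{(1+\omega)(R+2\rho)} .
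\end{equation}
The first claim follows from \eqref{e:F}, \eqref{e:hess} and $\omega\le1/3$,
by treating $|\nabla\rho\cdot e|\le1/4$ and $|\nabla\rho\cdot e|\ge1/4$ separately.

Let $\delta>0$ be small, and let $\rho$ be small depending on $\delta$.
If $|\nabla\rho\cdot e|\le\delta$, then $\rho''e\cdot e\ge(1-3\delta)/R$ by \eqref{e:hess}.
Otherwise $\rho/R\le\delta(\nabla\rho\cdot e)^2$. Combining the two cases gives
\begin{equation}\label{e:low}
F_*''\ge\sqrt3\,(1-3\delta)\Bigl(\nabla\rho\otimes\nabla\rho+\frac\rho RI\Bigr).
\end{equation}
In particular, every eigenvalue $\mu$ of $F_*''$ is at least $\mu_0=\sqrt3(1-3\delta)\rho/R$.
By Lemma \ref{l:rho}, these eigenvalues approach the set $\{0,\sqrt3\}$ as $\rho\to0$.
Since $f(\mu)/\mu\to2$ as $\mu\to0$ and $f(\sqrt3)=\sqrt3/8$, we have $f(\mu)\ge(1-\delta)(\mu+15\mu_0)/8$ in both cases. Thus
\[ f(F_*'')\ge\frac{1-\delta}{8}\,(F_*''+15\mu_0I), \]
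and the second claim follows from \eqref{e:low}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Consider a sequence of resonances with $k\to\infty$ and $\tau=\mathcal{O}(k^{1/3})$.
We have to bound $\liminf\tau k^{-1/3}$ from below. Normalize $\|w\|=1$. Then \eqref{e:im} with $\chi=1$ gives
\begin{equation}\label{e:apriori}
D[w]+\|w/\rho\|^2=\mathcal{O}(k^{4/3}).
\end{equation}
Fix $0<\zeta<\zeta_1$ and a small $\eta>0$.
Below, $C'$ denotes constants independent of $\eta$ and $k$, while the terms $\mathcal{O}(\cdot)$ and $o(\cdot)$ may depend on $\eta$.

Take a smooth $0\le\chi(\rho)\le1$ which equals $1$ for $\rho\le\rho_\eta/2$ and $0$ for $\rho\ge\rho_\eta$, and set $v=\chi w$.
We apply \eqref{e:re} with the cutoff $1-\chi$.
By the first part of Lemma \ref{l:curv} and \eqref{e:apriori}, we get $k^2\|w-v\|^2=\mathcal{O}(k^{4/3})$. Hence $\|v\|\to1$.

The imaginary part of \eqref{e:id} without cutoff reads
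\[ 2k\tau=\int f(F_*'')\nabla w\cdot\nabla\bar w-\int(\IM q)|w|^2 . \]
The last term is bounded by $C'\eta k^{4/3}+\mathcal{O}(1)$, by \eqref{e:q} and \eqref{e:apriori}.
Since $f(F_*'')\ge0$, Lemma \ref{l:curv} implies
\begin{equation}\label{e:1}
2k\tau\ge(1-\eta)\frac{\sqrt3}{8}\Bigl(\|\chi\partial_\rho w\|^2+\frac{16}{R}\int\rho\chi^2|\nabla w|^2\Bigr)
-C'\eta k^{4/3}-\mathcal{O}(1).
\end{equation}

By \eqref{e:apriori}, we have $\|\chi\partial_\rho w\|^2=\|\partial_\rho v\|^2+\mathcal{O}(k^{2/3})$.
For the second term we test \eqref{e:w} with $\rho\chi^2\bar w$ and take absolute values. Lemma \ref{l:sign} and \eqref{e:q} give
\[ k^2\int\rho|v|^2\le\int\rho\chi^2|\nabla w|^2+\mathcal{O}\bigl(D[w]^{1/2}+\|w/\rho\|\bigr)
=\int\rho\chi^2|\nabla w|^2+\mathcal{O}(k^{2/3}). \]
With $\sigma=(16k^2/R)^{1/3}$, the inequality \eqref{e:1} therefore becomes
\begin{equation}\label{e:2}
2k\tau\ge(1-\eta)\frac{\sqrt3}{8}\Bigl(\|\partial_\rho v\|^2+\sigma^3\int\rho|v|^2\Bigr)-C'\eta k^{4/3}-o(k^{4/3}).
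\end{equation}

We finally use \eqref{e:ric} with
\[ h(\rho)=\sigma\,\frac{\mathrm{Ai}'(\sigma\rho-\zeta)}{\mathrm{Ai}(\sigma\rho-\zeta)} . \]
Since $\zeta<\zeta_1$, this function is smooth on $[0,\infty)$, and $h'+h^2=\sigma^3\rho-\zeta\sigma^2$.
The asymptotics of the Airy function give $|h'|\le C'\sigma^2$ and $|h|\le C'\sigma(1+\sigma\rho)$.
Thus \eqref{e:ric} extends to $v$ by density and Lemma \ref{l:hardy}.
On the support of $v$ we have $\bigl||\nabla\rho|^2-1\bigr|\le C\eta$ and $|\Delta\rho|\le C\eta/\rho$. Hence
\[ \|\partial_\rho v\|^2+\sigma^3\int\rho|v|^2
\ge\zeta\sigma^2\|v\|^2-C'\eta\int(\sigma^2+\rho^{-2})|v|^2
\ge\zeta\sigma^2\|v\|^2-C'\eta k^{4/3}. \]
We insert this into \eqref{e:2}, and let $k\to\infty$, then $\eta\to0$, and then $\zeta\to\zeta_1$. The result is
\[ \liminf\frac{\tau}{k^{1/3}}\ge\frac{\sqrt3}{16}\Bigl(\frac{16}{R}\Bigr)^{2/3}\zeta_1
=2^{-1/3}\cos\frac\pi6\,\zeta_1R^{-2/3}. \]
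This statement is invariant under dilations of $K$, and the theorem follows.
\end{proof}

\end{document}
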